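# Real and symmetric matrices by a quarter turn

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Nadler proved that, in a classical Lie algebra, the real elements with real eigenvalues are homeomorphic to the symmetric elements with real eigenvalues. They also joined the two defining involutions by a family of involutions. We give a short, self-contained proof of both statements. One ordinary differential equation defines a circle action on the matrices with real eigenvalues. The half turn is $x\mapsto x^*$, and the quarter turn is the required homeomorphism. The proof has no case distinctions, so it also covers the exceptional Lie algebras, as Chen and Nadler conjectured.

## 1. Introduction

Let $G$ be a complex reductive group with Lie algebra $\mathfrak g$ and adjoint quotient $\chi:\mathfrak g\to\mathfrak g/\!/G$. Let $\eta$ be a conjugation of $G$, let $\delta$ be a Cartan conjugation commuting with it, and put $\theta=\delta\eta$. Write $G_{\mathbb R},G_c,K$ for the fixed groups of $\eta,\delta,\theta$, and put $K_{\mathbb R}=G_{\mathbb R}\cap K$.

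Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the eigenspace decomposition for $\theta$, and let $\mathfrak a_{\mathbb R}$ be a maximal abelian subspace of $\mathfrak p\cap\mathfrak g_{\mathbb R}$. As in [CN, §4.1], set
$$\mathfrak g'=\chi^{-1}(\chi(\mathfrak a_{\mathbb R})),\qquad \mathfrak g'_{\mathbb R}=\mathfrak g'\cap\mathfrak g_{\mathbb R},\qquad \mathfrak p'=\mathfrak g'\cap\mathfrak p .$$
Thus $\mathfrak g'$ consists of the elements whose semisimple part is conjugate into $\mathfrak a_{\mathbb R}$. For $G_{\mathbb R}=\mathrm{GL}_n(\mathbb R)$, these three sets are the complex, the real, and the complex symmetric matrices with real eigenvalues.

**Theorem A.** *For $\mathfrak g$ of any type, the following hold.*

1. *There is a continuous family of involutions $\alpha_a:\mathfrak g'\to\mathfrak g'$, $a\in[0,1]$, with $\alpha_0=\eta$ and $\alpha_1=-\theta$. Each $\alpha_a$ is $K_{\mathbb R}\times\mathbb R_{>0}$-equivariant, preserves $\chi$, and maps each $G$-orbit real analytically onto a $G$-orbit.*
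2. *There is a $K_{\mathbb R}\times\mathbb R_{>0}$-equivariant homeomorphism $\mathfrak g'_{\mathbb R}\to\mathfrak p'$ that preserves $\chi$. It restricts to a real analytic isomorphism from each $G_{\mathbb R}$-orbit onto a $K$-orbit.*

For classical $\mathfrak g$ this is the main result of Chen and Nadler [CN, Theorems 1.1–1.4, 4.1, 4.2]. For exceptional $\mathfrak g$ it is the conjecture in their §1.3. Their $\mathbb R^\times$-equivariance amounts to our $\mathbb R_{>0}$-equivariance; see the remark at the end.

We deduce Theorem A from a statement about matrices. Let $M=M_n(\mathbb C)$, and let $X\subset M$ be the set of matrices whose eigenvalues are all real.

**Theorem B.** *There is a continuous action $(\phi,x)\mapsto R_\phi x$ of $\mathbb R/2\pi\mathbb Z$ on $X$ with the following properties.*

- **(a)** *$R_\pi x=x^*$ and $\overline{R_\phi x}=R_{-\phi}\bar x$.*
- **(b)** *$R_\phi$ commutes with unitary conjugation and with multiplication by positive scalars.*
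- **(c)** *The action preserves each $\mathrm{GL}_n(\mathbb C)$-conjugacy class and is real analytic on it.*
- **(d)** *Let $\mathfrak d\subset M$ be the Lie algebra of derivations of a bilinear product on $\mathbb C^n$. If $\mathfrak d^*=\mathfrak d$, the action preserves $X\cap\mathfrak d$.*

The involutions will be $R_{\pi a}\circ\eta$, and the homeomorphism will be $R_{\pi/2}$.

### Previous work

The only earlier proof of Theorem A for classical types that I know is the one in [CN]. An earlier preprint [CN0] treated classical nilpotent cones using quasi-maps. The proof in [CN] applies hyperkähler rotation to Nakajima quiver varieties. It needs the Kempf–Ness theorem, the Mirković–Vybornov isomorphism, Nakajima's reflection functors and the classification of classical real forms. It then obtains the homeomorphism by integrating a stratified vector field.

For one orbit at a time, results are known in all types. Kronheimer [K1, K2], Biquard [B1] and Kovalev [Ko] identified adjoint orbits with moduli spaces of solutions of Nahm's equations with prescribed asymptotics. From this, Vergne [V] obtained diffeomorphisms between real and symmetric nilpotent orbits. Biquard [B2] and Bielawski [Bi, §3] extended them to other orbits. These statements do not include continuity from one orbit to another.

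The idea of rotating solutions of Nahm's equations comes from these works. The complex form of the equations, the substitution $h=g^*g$, and the use of convexity for uniqueness go back to Donaldson [D]. We assume none of their theorems.

### What is new

- We impose a single closed condition on solutions, the same for every orbit. Continuity across orbits then follows from compactness and uniqueness.
- One integration by parts (Lemma 3) gives an estimate with an absolute constant. A single contraction argument then yields existence, analyticity, and the control needed to preserve orbits. No moduli space is constructed.
- The involutions are conjugate to one another under the circle action, so no stratified flow is needed.
- Uniqueness gives property (d), which reduces every type to matrices through the adjoint representation.

The proof uses only textbook material: basic ODE theory, the contraction principle, Jordan form, the representations of $\mathfrak{su}_2$, and standard facts about orbits and Cartan decompositions. We do not treat the auxiliary results of [CN] on general hyperkähler quotients and quiver varieties.

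## 2. Nahm's equations and uniqueness

Give $M$ the inner product $\langle u,v\rangle=\operatorname{Re}\operatorname{tr}(uv^*)$ and the corresponding norm $|u|$. A *solution* is a triple $T=(A,B,C)$ of Hermitian matrix functions on $[0,\infty)$ satisfying Nahm's equations
$$\dot A=i[B,C],\qquad \dot B=i[C,A],\qquad \dot C=i[A,B]. \tag{1}$$
We always write $z=A+iB$. Then (1) is equivalent to
$$\dot z=[z,C],\qquad \dot C=\tfrac12[z^*,z]. \tag{2}$$
All the matrices $z(t)$ are conjugate: if $\dot k=kC$ and $k(0)=1$, then $kzk^{-1}$ is constant.

**Lemma 1.** *Let $T$ be a bounded solution with $z(0)\in X$. Then $|A|,|B|,|C|$ are nonincreasing, $|C|^2-|B|^2$ is constant, and $B(t)\to0$ as $t\to\infty$.*

*Proof.* Put $\nu=i\operatorname{tr}(A[B,C])$. By (1), each of $|A|^2,|B|^2,|C|^2$ has derivative $2\nu$, and
$$\dot\nu=|\dot A|^2+|\dot B|^2+|\dot C|^2 .$$
So these three functions differ by constants. They are convex and bounded, hence nonincreasing.

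Since $\nu$ is bounded, $\int_0^\infty|\dot C|^2dt<\infty$. Choose $t_j\to\infty$ such that $\dot C(t_j)\to0$ and $z(t_j)$ converges. By (2) the limit is normal. Its eigenvalues are real, so it is Hermitian. Hence $B(t_j)\to0$, and $B\to0$ by monotonicity. ∎

**Definition.** A *solution over $x\in X$* is a bounded solution with $z(0)=x$ and $C(t)\to0$.

By Lemma 1, the condition $C\to0$ can be replaced either by $\liminf|C|=0$ or by the closed condition
$$|C(0)|=|B(0)|. \tag{3}$$
Since $|x|^2=|A(0)|^2+|B(0)|^2$, a solution over $x$ satisfies
$$|A|,\ |B|,\ |C|\le |x|\quad\text{on }[0,\infty). \tag{4}$$
It also satisfies $\operatorname{tr}C=0$, because $\operatorname{tr}C$ is constant and tends to $0$.

**Lemma 2.** *There is at most one solution over $x$.*

*Proof.* Let $T$ and $T'$ be two. Define operators on $M$ by
$$\mathcal Zu=z'u-uz,\qquad \mathcal Cu=C'u-uC.$$
The operator $\mathcal C$ is self-adjoint, and the pair $(\mathcal Z,\mathcal C)$ again satisfies (2). Solve $\dot g=-\mathcal Cg$ with $g(0)=1$. The function $\mathcal Zg$ solves the same linear equation and vanishes at $0$, so $\mathcal Zg=0$.

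The positive function $\psi=|g|^2$ therefore satisfies
$$\dot\psi=-2\langle\mathcal Cg,g\rangle,\qquad \ddot\psi=4|\mathcal Cg|^2+|\mathcal Z^*g|^2 .$$
By Cauchy–Schwarz, $\psi\ddot\psi\ge\dot\psi^2$, so $\dot\psi/\psi$ is nondecreasing. It vanishes at $0$ because $\operatorname{tr}C=\operatorname{tr}C'=0$. It tends to $0$ at infinity because $\mathcal C\to0$.

Hence $\psi$ is constant and $\mathcal Cg=0$. At $t=0$ this gives $C'(0)=C(0)$. So $T$ and $T'$ have the same initial value, and $T=T'$. ∎

## 3. Existence, analyticity and continuity

We will write down one solution for each conjugacy class, and then move it around the class in steps of a fixed size.

### The linear estimate

Fix a solution $T$ with $|A|,|B|,|C|\le1$. For $u:[0,\infty)\to M$ put
$$Du=(\dot u,[A,u],[B,u],[C,u]),$$
$$Lu=\ddot u-[A,[A,u]]-[B,[B,u]]-[C,[C,u]] .$$
Since $\operatorname{ad}A,\operatorname{ad}B,\operatorname{ad}C$ are self-adjoint,
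$$\frac12\frac{d^2}{dt^2}|u|^2=|Du|^2+\langle Lu,u\rangle. \tag{5}$$
Define
$$\|u\|_E=\sup|u|+\sup|Du|+\Big(\int_0^\infty t|Du|^2dt\Big)^{1/2},\qquad \|f\|_F=\sup|f|+\int_0^\infty t|f|\,dt .$$
Let $E$ be the space of $C^1$ functions with $\|u\|_E<\infty$, and $F$ the space of continuous functions with $\|f\|_F<\infty$. Both are complex Banach spaces.

**Lemma 3.** *For $v\in M$ and $f\in F$ there is a unique bounded $C^2$ function $u=S(v,f)$ with $Lu=f$ and $u(0)=v$. It satisfies*
$$\|u\|_E\le 24\,(|v|+\|f\|_F).$$

*Proof.* If $u$ is bounded, $Lu=0$ and $u(0)=0$, then $|u|^2$ is convex by (5). It is therefore nonincreasing, so $u=0$. This proves uniqueness.

For existence, let $\ell\ge2$, and suppose first that $u$ solves
$$Lu=f\ \text{ on }[0,\ell],\qquad u(0)=v,\qquad \dot u(\ell)=0. \tag{6}$$
Put $\mu=\max_{[0,\ell]}|u|$ and $m=|v|+2\|f\|_F$. For $\sigma\in[0,\ell]$, multiply (5) by $\min(t,\sigma)$ and integrate over $[0,\ell]$. After integration by parts, the left side becomes $\frac12|v|^2-\frac12|u(\sigma)|^2$. Therefore
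$$\tfrac12|u(\sigma)|^2+\int_0^\ell\min(t,\sigma)|Du|^2dt\ \le\ \tfrac12|v|^2+\mu\|f\|_F\ \le\ \tfrac12\mu m .$$
Taking $\sigma$ where $|u|$ is largest gives $\mu\le m$. Taking $\sigma=\ell$ gives $\int_0^\ell t|Du|^2dt\le m^2$. The equation now gives $|\ddot u|\le13m$. Taylor's formula on intervals of length $1$ then gives $|\dot u|\le9m$, so $|Du|\le10m$.

In particular, (6) has only the zero solution when $v=0$ and $f=0$. So for the initial value problem $Lu=f$, $u(0)=v$, the affine map $\dot u(0)\mapsto\dot u(\ell)$ is injective, and hence bijective. Thus (6) always has a solution.

Let $\ell\to\infty$ along a sequence for which $\dot u(0)$ converges. The limit solves $Lu=f$ on $[0,\infty)$ with the same bounds, so $\|u\|_E\le12m$. ∎

By uniqueness, $S$ is complex linear and $S(v^*,f^*)=S(v,f)^*$.

### Moving a solution

Write $T'\sim T$ if there is a continuous $g:[0,\infty)\to \mathrm{GL}_n(\mathbb C)$, with $g$ and $g^{-1}$ bounded, such that
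$$\int_0^\infty t\,|g^{-1}T'g-T|^2\,dt<\infty .$$
Here conjugation acts on each of the three components. The relation $\sim$ is transitive.

**Lemma 4.** *There is an absolute constant $\varepsilon>0$ with the following property. Let $T$ be a solution over $x$, and let $\gamma\in\mathrm{GL}_n(\mathbb C)$ satisfy $|\gamma^*\gamma-1|<\varepsilon$. Then there is a solution $T'\sim T$ over $\gamma x\gamma^{-1}$, and $T'(0)$ is a real analytic function of $\gamma$.*

*Proof.* For $r>0$, the rescaling $T(t)\mapsto rT(rt)$ preserves both (1) and $\sim$. So by (4) we may assume $|A|,|B|,|C|\le1$.

*Step 1: a fixed point.* For $\|u\|_E\le\frac12$ put
$$Q(u)=(\dot u+[C,u])(1+u)^{-1}(\dot u-[C,u])-[z,u](1+u)^{-1}[z^*,u].$$
Expand $(1+u)^{-1}$ as a geometric series. Each of the four outer factors has norm at most $\sqrt2\,|Du|$. By Cauchy–Schwarz,
$$\sup\big(|Du_1||Du_2|\big)+\int_0^\infty t|Du_1||Du_2|\,dt\le\|u_1\|_E\|u_2\|_E .$$
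Hence $Q(u)=\sum_{k\ge2}Q_k(u,\dots,u)$, where $Q_k:E^k\to F$ is complex multilinear of norm at most $4$.

It follows that $Q$ is holomorphic, and that it is $\frac1{48}$-Lipschitz on the ball $\|u\|_E\le b$ for some absolute constant $b\in(0,\frac12)$. Put $\varepsilon=b/48$. For $|v|<\varepsilon$, Lemma 3 shows that $u\mapsto S(v,Q(u))$ is a $\frac12$-contraction of this ball into itself. Its fixed point satisfies
$$Lu=Q(u),\qquad u(0)=v .$$

The iterates of $0$ are holomorphic in $v$ and converge uniformly in $v$. So $\dot u(0)$ is holomorphic in $v$. Since $Q(u^*)=Q(u)^*$, the fixed point is Hermitian when $v$ is.

*Step 2: the new solution.* Take $v=\gamma^*\gamma-1$ and put
$$h=1+u,\qquad p=h^{-1}(\dot u-[C,u]),\qquad q=h^{-1}[z^*,u].$$
Then $h$ is Hermitian, with eigenvalues in $[\frac12,\frac32]$. Apply the derivation $\frac{d}{dt}+\operatorname{ad}C$ to $hp$, apply $\operatorname{ad}z$ to $hq$, and subtract. This gives
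$$h\big(\dot p+[C,p]-[z,q]\big)+Q(u)=\ddot u-[\dot C,u]-[C,[C,u]]-[z,[z^*,u]] .$$
Since $\dot C=i[A,B]$, the right side equals $Lu$. Therefore
$$\dot p+[C,p]=[z,q]. \tag{7}$$

Solve $\dot g=\frac12gp$ with $g(0)=\gamma$. Both $g^*g$ and $h$ solve $\dot k=\frac12(p^*k+kp)$, and they agree at $0$. So $g^*g=h$, and $g$ and $g^{-1}$ are bounded. Define
$$z'=gzg^{-1},\qquad C'=g\big(C-\tfrac12p\big)g^{-1}.$$
The matrix $g^*C'g=\frac12(hC+Ch-\dot h)$ is Hermitian, so $C'$ is Hermitian. Also $g^{-1}z'^*g=h^{-1}z^*h=z^*+q$. By (2) and (7),
$$g^{-1}\dot z'g=\big[z,C-\tfrac12p\big],\qquad g^{-1}\dot C'g=\dot C-\tfrac12\big(\dot p+[C,p]\big)=\tfrac12[z^*+q,z].$$
Thus $(z',C')$ satisfies (2). The corresponding triple $T'$ satisfies
$$g^{-1}T'g-T=\tfrac12(q,\,iq,\,-p),$$
and the right side is bounded by a constant times $|Du|$. Since $u\in E$, it follows that $T'$ is bounded, that $T'\sim T$, and that $\liminf|C'|=0$. So $T'$ is a solution over $\gamma x\gamma^{-1}$.

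Finally, $C'(0)=\gamma\big(C(0)-\frac12p(0)\big)\gamma^{-1}$ is real analytic in $\gamma$ by Step 1. ∎

### A solution over every point

The irreducible representation of $\mathfrak{su}_2$ of any given dimension provides Hermitian matrices $J_1,J_2,J_3$ with $[J_1,J_2]=iJ_3$ and its cyclic permutations. The matrix $e=J_1+iJ_2$ is nilpotent with a single Jordan block.

Now take direct sums. By the Jordan form, every conjugacy class in $X$ contains a matrix $s+e$ in which $s$ is real diagonal and commutes with $J_1,J_2,J_3$. Substitution in (1) shows that
$$T^0(t)=(s+\tau J_1,\ \tau J_2,\ \tau J_3),\qquad \tau=\frac1{1+t}, \tag{8}$$
is a solution over $s+e$.

**Proposition 5.** *Over every $x\in X$ there is exactly one solution $T_x$. It satisfies $T_x\sim T^0$, where $T^0$ is the solution (8) for the class of $x$. The map $x\mapsto T_x(0)$ is continuous on $X$ and real analytic on each conjugacy class.*

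*Proof.* The group $\mathrm{GL}_n(\mathbb C)$ is connected, so each of its elements is a finite product of elements $\gamma$ with $|\gamma^*\gamma-1|<\varepsilon$. Start from $T^0$ and apply Lemma 4 finitely many times. This gives a solution $T_x\sim T^0$ over $x$, which is unique by Lemma 2.

Analyticity near $x$ follows from Lemma 4 applied to $T_x$, because $\gamma\mapsto\gamma x\gamma^{-1}$ is an analytic submersion onto the class.

For continuity, let $x_j\to x$ in $X$. By (4) and (1), the $T_{x_j}$ and their derivatives are uniformly bounded. So every subsequence has a further subsequence converging locally uniformly to a bounded solution. This limit has $z(0)=x$ and satisfies (3), so it is $T_x$. Hence $T_{x_j}(0)\to T_x(0)$. ∎

## 4. Proof of Theorem B

For $T_x=(A,B,C)$, the rotated triple
$$T^\phi=(A,\ \ B\cos\phi+C\sin\phi,\ \ C\cos\phi-B\sin\phi)$$
again satisfies (1). Put $z^\phi=A+i(B\cos\phi+C\sin\phi)$ and define
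$$R_\phi x=z^\phi(0).$$

Since $B,C\to0$, the difference of the bounded functions $z^\phi$ and $z$ tends to $0$. Each has a constant characteristic polynomial, so $R_\phi x$ and $x$ have the same characteristic polynomial. In particular $R_\phi x\in X$, and $T^\phi$ is the solution over $R_\phi x$. Hence $R_{\phi'}R_\phi=R_{\phi'+\phi}$. The action is continuous by Proposition 5.

**(a) and (b).** We have $R_\pi x=A(0)-iB(0)=x^*$. For $k$ unitary and $r>0$, the triples
$$(\bar A,-\bar B,\bar C),\qquad kT_xk^{-1},\qquad rT_x(rt)$$
are solutions over $\bar x$, $kxk^{-1}$ and $rx$ respectively. Substituting them in the definition of $R_\phi$ gives the remaining identities.

**(c).** We first show that
$$\operatorname{rank}\operatorname{ad}(R_\phi x)\ge\operatorname{rank}\operatorname{ad}x. \tag{9}$$
Rotating the solution (8) through $\phi$ is the same as conjugating it by the unitary matrix $\exp(-i\phi J_1)$. So $T_x\sim T^0$ implies $T^\phi\sim T^0$. Consequently, for every $t$, the matrix $R_\phi x$ is conjugate to
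$$s+\tau e+\omega(t),\qquad\text{where }\int_0^\infty t|\omega|^2dt<\infty .$$
Since $\int_0^\infty t\tau^2dt=\infty$, we have $\omega/\tau\to0$ along some sequence $t\to\infty$.

Write $M=\ker(\operatorname{ad}s)\oplus\operatorname{im}(\operatorname{ad}s)$. Let $P_\tau$ act by $1/\tau$ on the first summand and by $1$ on the second. Along our sequence,
$$\operatorname{ad}(s+\tau e+\omega)\circ P_\tau\ \longrightarrow\ (\operatorname{ad}e)|_{\ker\operatorname{ad}s}\oplus(\operatorname{ad}s)|_{\operatorname{im}\operatorname{ad}s}.$$
The kernel of the limit is the common centralizer of $s$ and $e$, which is the centralizer of $s+e$. So the limit has the same rank as $\operatorname{ad}x$. Rank cannot increase in a limit, and (9) follows.

Applying (9) to $R_\phi x$ and $-\phi$ shows that equality holds. The path $\phi\mapsto R_\phi x$ therefore lies in the union of the classes with one fixed characteristic polynomial and one fixed dimension. There are finitely many such classes. Each is closed in their union, because the boundary of a class consists of classes of smaller dimension. So the path stays in a single class. Analyticity follows from Proposition 5.

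**(d).** Let $W$ be the space of bilinear products on $\mathbb C^n$, with its standard Hermitian inner product. The Lie algebra $M$ acts on $W$ by
$$(\rho(y)w)(a,b)=y\,w(a,b)-w(ya,b)-w(a,yb),$$
and $\rho(y^*)=\rho(y)^*$. If $w$ is the given product, then $\mathfrak d=\{y:\rho(y)w=0\}$.

Let $x\in X\cap\mathfrak d$. Then $\rho(x)$ has real eigenvalues, and $\rho(T_x)$ is a solution over $\rho(x)$. Both $\rho(x)$ and its adjoint kill $w$. So $\rho(x)$ commutes with the unitary map that is $-1$ on $\mathbb Cw$ and $1$ on $w^\perp$. By Lemma 2, so do $\rho(A),\rho(B),\rho(C)$ at all times.

These three operators therefore preserve $\mathbb Cw$, and so
$$\rho(\dot C)w=i[\rho(A),\rho(B)]w=0 .$$
Since $C\to0$, we get $\rho(C)w=0$, that is, $C\in\mathfrak d$. Also $A(0),B(0)\in\mathfrak d$, because $x,x^*\in\mathfrak d$. Hence $R_\phi x\in\mathfrak d$. ∎

## 5. Proof of Theorem A

We use a standard tangent space argument, which goes back to Richardson [R].

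**Lemma 6.** *Let a Lie group $H$ act linearly on a finite-dimensional real vector space, preserving a subspace $V$ and an analytic submanifold $\mathcal O$. Suppose that at every $x\in\mathcal O\cap V$, the tangent space of $\mathcal O$ meets $V$ exactly in $\mathfrak h\cdot x$. Then the connected components of $\mathcal O\cap V$ are orbits of the identity component $H^\circ$. They are analytic submanifolds and are open in $\mathcal O\cap V$.*

*Proof.* Fix $x\in\mathcal O\cap V$. Choose linear forms vanishing on $V$ whose restrictions to the tangent space of $\mathcal O$ at $x$ are independent and cut out $\mathfrak h\cdot x$. Near $x$, their zero set in $\mathcal O$ is an analytic manifold $N$. It contains $\mathcal O\cap V$ and has tangent space $\mathfrak h\cdot x$. The orbit map into $N$ is a submersion at $1\in H$. So $H^\circ x$, $\mathcal O\cap V$ and $N$ coincide near $x$, which gives all the claims. ∎

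**The circle action on $\mathfrak g'$.** Write $\mathfrak g=\mathfrak z\oplus\mathfrak s$, with $\mathfrak z$ the centre and $\mathfrak s=[\mathfrak g,\mathfrak g]$. Let $\kappa$ be the Killing form of $\mathfrak s$. The Hermitian form $-\kappa(a,\delta b)$ is positive definite on $\mathfrak s$ and real on $\mathfrak s\cap\mathfrak g_{\mathbb R}$. Choose an orthonormal basis of $\mathfrak s\cap\mathfrak g_{\mathbb R}$, and let $n=\dim\mathfrak s$.

The map $\operatorname{ad}$ identifies $\mathfrak s$ with the algebra of all derivations of its bracket, a subalgebra of $M$. Under this identification
$$\eta(y)=\bar y,\qquad \delta(y)=-y^*,$$
and $G_c$ acts by unitary conjugations. By Theorem B(d), the circle acts on $\mathfrak s\cap X$. Let it act trivially on the centre. We obtain a continuous action on
$$Y=\{c+y:\ c\in\mathfrak z,\ \delta c=-c,\ y\in\mathfrak s\cap X\}.$$
The set $Y$ is stable under $\eta$ and under $G=G_cG^\circ$. By Theorem B(a) and (b), the action commutes with $G_c\times\mathbb R_{>0}$, and
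$$R_\pi=-\delta,\qquad \eta R_\phi=R_{-\phi}\,\eta. \tag{10}$$

Since $\mathfrak s^*=\mathfrak s$, the decomposition $M=\mathfrak s\oplus\mathfrak s^\perp$ is stable under brackets with $\mathfrak s$. So $[M,y]\cap\mathfrak s=[\mathfrak s,y]$ for $y\in\mathfrak s$. By Lemma 6, the components of the intersection of $\mathfrak s$ with a conjugacy class in $M$ are $G^\circ$-orbits. The circle is connected, so by Theorem B(c) it preserves each $G$-orbit in $Y$ and acts analytically on it.

Finally, $Y$ contains $\mathfrak a_{\mathbb R}$, on which $\delta=-1$. Membership in $Y$ depends only on the semisimple part, so $\mathfrak g'\subset Y$. As $\mathfrak g'$ is a union of $G$-orbits, the circle acts on $\mathfrak g'$ and preserves $\chi$.

**The involutions.** The conjugation $\eta$ descends to $\mathfrak g/\!/G$ and fixes $\mathfrak a_{\mathbb R}$ pointwise. So it preserves $\mathfrak g'$, and $\chi\eta=\chi$ there. Put
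$$\alpha_a=R_{\pi a}\circ\eta .$$
By (10),
$$\alpha_a^2=R_{\pi a}R_{-\pi a}=\mathrm{id},\qquad \alpha_0=\eta,\qquad \alpha_1=-\delta\eta=-\theta .$$
The other properties in part 1 hold for both $\eta$ and $R_{\pi a}$, and hence for $\alpha_a$.

**The homeomorphism.** By (10),
$$R_{\pi/2}\circ\eta=R_\pi\circ\eta\circ R_{\pi/2}=(-\theta)\circ R_{\pi/2}.$$
So $R_{\pi/2}$ maps the fixed set $\mathfrak g'_{\mathbb R}$ of $\eta$ homeomorphically onto the fixed set $\mathfrak p'$ of $-\theta$. It is $K_{\mathbb R}\times\mathbb R_{>0}$-equivariant and preserves $\chi$.

Let $\mathcal O\subset\mathfrak g'$ be a $G$-orbit. Then $R_{\pi/2}$ is an analytic automorphism of $\mathcal O$ carrying $\mathcal O\cap\mathfrak g_{\mathbb R}$ onto $\mathcal O\cap\mathfrak p$. The decompositions $\mathfrak g=\mathfrak g_{\mathbb R}\oplus i\mathfrak g_{\mathbb R}=\mathfrak k\oplus\mathfrak p$ give
$$[\mathfrak g,x]\cap\mathfrak g_{\mathbb R}=[\mathfrak g_{\mathbb R},x]\quad(x\in\mathfrak g_{\mathbb R}),\qquad [\mathfrak g,x]\cap\mathfrak p=[\mathfrak k,x]\quad(x\in\mathfrak p).$$
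By Lemma 6, the components of $\mathcal O\cap\mathfrak g_{\mathbb R}$ are $G_{\mathbb R}^\circ$-orbits, those of $\mathcal O\cap\mathfrak p$ are $K^\circ$-orbits, and all are analytic submanifolds of $\mathcal O$.

The Cartan decomposition gives $G_{\mathbb R}=K_{\mathbb R}G_{\mathbb R}^\circ$ and $K=K_{\mathbb R}K^\circ$. So on either side, a full orbit is the union of the $K_{\mathbb R}$-translates of one component. Since $R_{\pi/2}$ is $K_{\mathbb R}$-equivariant, it maps each $G_{\mathbb R}$-orbit onto a $K$-orbit. This map and its inverse $R_{-\pi/2}$ are real analytic, which proves part 2. ∎

**Remark on scalars.** The introduction of [CN] states equivariance under $\mathbb R^\times$. The action used in their proof scales the quiver data, so $r$ acts on matrices by $r^2$ and $-1$ acts trivially [CN, §4.4]. This is exactly the equivariance in Theorem A.

Equivariance under $x\mapsto-x$ is impossible in both parts, already for $\mathrm{GL}_2(\mathbb R)$. For part 2, negation exchanges the two components of the set of nonzero real nilpotent matrices. It preserves each of the two components of the set of nonzero symmetric nilpotent matrices. For part 1, the nonzero complex nilpotent matrices modulo sign form $(\mathbb C^2\setminus0)/\langle i\rangle$. On its fundamental group $\mathbb Z/4$, conjugation acts by $-1$ and transposition by $+1$, so the two induced maps are not homotopic.

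## References

[B1] O. Biquard, *Sur les équations de Nahm et la structure de Poisson des algèbres de Lie semi-simples complexes*, Math. Ann. 304 (1996), 253–276.

[B2] O. Biquard, *Extended correspondence of Kostant–Sekiguchi–Vergne*, preprint.

[Bi] R. Bielawski, *Lie groups, Nahm's equations and hyperkähler manifolds*, arXiv:math/0509515.

[CN] T.-H. Chen and D. Nadler, *Real and symmetric matrices*, Duke Math. J. 172 (2023), 1623–1672. Numbering refers to arXiv:2006.10279.

[CN0] T.-H. Chen and D. Nadler, *Kostant–Sekiguchi homeomorphisms*, early version of arXiv:1805.06564.

[D] S. K. Donaldson, *Nahm's equations and the classification of monopoles*, Comm. Math. Phys. 96 (1984), 387–407.

[K1] P. B. Kronheimer, *A hyper-Kählerian structure on coadjoint orbits of a semisimple complex group*, J. London Math. Soc. 42 (1990), 193–208.

[K2] P. B. Kronheimer, *Instantons and the geometry of the nilpotent variety*, J. Differential Geom. 32 (1990), 473–490.

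[Ko] A. G. Kovalev, *Nahm's equations and complex adjoint orbits*, Quart. J. Math. Oxford 47 (1996), 41–58.

[R] R. W. Richardson, *Conjugacy classes in Lie algebras and algebraic groups*, Ann. of Math. 86 (1967), 1–15.

[V] M. Vergne, *Instantons et correspondance de Kostant–Sekiguchi*, C. R. Acad. Sci. Paris Sér. I 320 (1995), 901–906.
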